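# Asymptotic stability of a falling viscous drop

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a drop moving under gravity through an unbounded liquid, governed by the two-phase Navier–Stokes equations with surface tension in three dimensions. For all density and viscosity ratios and every Bond number, we prove that at small Archimedes (Reynolds) number there is a steadily falling drop, and that it is nonlinearly asymptotically stable. No symmetry is imposed on the perturbations. In particular, for any two liquids, every sufficiently small spherical drop released from rest converges to its terminal velocity and shape. We also construct steadily falling drops at every Archimedes number when the Bond number is small.

## 1. Introduction

A drop of density $\rho_1$, viscosity $\mu_1$ and volume $4\pi R_0^3/3$ is immersed in a liquid of density $\rho_2$ and viscosity $\mu_2$. Let $\sigma$ be the surface tension and $\mathrm g$ the gravitational acceleration. Put
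$$\varrho=\frac{\rho_1}{\rho_2},\quad \lambda=\frac{\mu_1}{\mu_2},\quad \varepsilon=\frac{\rho_2\sigma R_0}{\mu_2^2},\quad \gamma=\frac{(\rho_1-\rho_2)\mathrm gR_0^2}{\sigma},\quad \alpha=\varepsilon|\gamma| .$$
Here $\varepsilon$ is the Laplace number and $\gamma$ is the Bond number. The Archimedes number $\alpha$ does not depend on $\sigma$ and plays the role of the Reynolds number.

Measure lengths in $R_0$ and velocities in $\sigma/\mu_2$, and subtract the hydrostatic pressure. The equations become
$$\begin{aligned}
&\varepsilon\rho(\partial_tv+v\cdot\nabla v)=\operatorname{div}T(v,p),\qquad \operatorname{div}v=0&&\text{in }\mathbb R^3\setminus\Gamma(t),\\
&[v]=0,\qquad [T(v,p)]n=-(\kappa+\gamma y_3)n,\qquad V_n=v\cdot n&&\text{on }\Gamma(t),
\end{aligned}\tag{1.1}$$
with $v\to0$ as $|y|\to\infty$. We have $(\rho,\mu)=(\varrho,\lambda)$ inside the drop and $(1,1)$ outside. The stress is $T(v,p)=2\mu Dv-pI$, where $Dv$ is the symmetric gradient. Brackets denote the inner minus the outer value, $n$ is the outer normal, $\kappa=\operatorname{div}_\Gamma n$, and $V_n$ is the normal velocity of $\Gamma(t)$.

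### Previous results

For $\varepsilon=0$, Hadamard and Rybczynski found a translating sphere that solves (1.1) for every $\gamma$; see [10]. With inertia, steady solutions were constructed for small data by Bemelmans [3], Solonnikov [16], and Eiter, Kyed and Shibata [7]. These solutions are perturbations of the rest state. The theorem of [7] concerns $\gamma\to0$ with $\varepsilon$ of order one. Its authors name the stability and bifurcation of the steady states as the purpose of their framework.

Local well-posedness of (1.1), and convergence to a sphere at rest in a bounded container without a persistent force, are treated in [6, 13]. For $\varepsilon=0$, Kojima, Hinch and Acrivos [14] predicted by modal analysis that the translating sphere is linearly stable for every positive surface tension. Computations show transient growth and finite-amplitude instability [8, 12]. Instability without surface tension is studied in [4].

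Nonlinear stability is known for two related models. Hishida [11] treats a rigid ball in a Navier–Stokes liquid. Gancedo, García-Juárez, Haziot, Patel and Strain [9] treat a bubble in a porous medium, with equal viscosities and any Bond number. In the latter model there is no inertia, and the interface satisfies a closed equation.

### New results

To our knowledge the following are new for (1.1).

1. Existence of steady drops at **arbitrary Bond number**, for small $\alpha$ (Theorem A(a)).
2. **Nonlinear asymptotic stability** of these drops, with a decay rate (Theorem A(b)). This is new also in the parameter regime of [7].
3. **Convergence to terminal velocity from rest** (Theorem A(c)).
4. Existence of steady drops at **arbitrary Archimedes number**, for small $\gamma$ (Theorem B).

We make no stability claim for large $\alpha$, where oscillatory instability is observed.

There are two main difficulties. First, at large Bond number gravity is not a perturbation of surface tension. We show that its linearized action on the shape is exactly skew-symmetric in an equivalent $H^{-1}$ inner product.

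Second, the steady flow has a wake of infinite kinetic energy, and sideways motion of the drop displaces the whole wake. We measure the far field in $\dot H^s$, $0<s<1/2$, which contains both the wake and the rest state. As in [7], the fall velocity is kept in the linear operator.

## 2. Setting and theorems

### Spaces

Let $B_R=\{|x|<R\}$, $S=\partial B_1$, $\omega=x/|x|$ and $\mathcal O=\{1/2<|x|<2\}$. We write $\|\cdot\|_q$ for the $L^q(\mathbb R^3)$ norm and $|\cdot|_m$ for the $H^m(S)$ norm. The spherical harmonic component of degree $l$ of $h$ is $h_l$. Let $\Pi$ be the projection onto degrees $l\ge2$, and set $H^m_*=\Pi H^m(S)$. The Leray projection is $\mathbb P$.

Second derivatives of velocities and gradients of pressures are taken separately on the two sides of $S$. One-sided traces carry the superscript $\pm$.

We use these standard facts about $\dot H^\theta(\mathbb R^3)$, $|\theta|<3/2$; see [1]. Multiplication by a test function is bounded. On distributions supported in a fixed ball, the $H^\theta$ and $\dot H^\theta$ norms are equivalent. For $0<s<1/2$, piecewise $H^1$ functions belong to $H^s$, and $\dot H^{1/2}\cdot\dot H^{1+s}\subset\dot H^s$.

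Fix a radial $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$. Let $Z$ run over the three vector fields $\chi\,(e_j\times x)\cdot\nabla$. They are divergence free and tangent to $S$. Put $L^2_Z=\{f\in L^2: Zf\in L^2\}$. For $0<s<1/2$ define the Hilbert spaces
$$\begin{aligned}
Y^s&=\dot H^{s-1}\cap L^2_Z,\\
V^s&=\{u\in\dot H^s\cap\dot H^1:\ \operatorname{div}u=0,\ Zu\in H^1\},\\
X^s&=\{u\in\dot H^{1+s}:\ \operatorname{div}u=0,\ \nabla^2u\in L^2_Z\},\\
P^s&=\{p:\ \nabla p\in Y^s,\ [p]\in H^{3/2}(S)\}/\text{constants}.
\end{aligned}$$
These spaces increase with $s$, and we usually omit the superscript. Set
$$\mathcal X=X\times P\times H^{7/2}_*,\qquad \mathcal Y=Y\times H^{3/2}(S)^3\times H^{5/2}_*,$$
and $\|u\|_{\rm loc}=\|u\|_{H^1(B_3)}+\|Zu\|_{H^1(B_3)}$. The Sobolev and trace inequalities, applied to $u$ and $Zu$, give
$$\begin{aligned}
&\|(u,Zu)\|_\infty+\|(\nabla u,Z\nabla u)\|_{L^3\cap L^6}+\|\mu\Delta u\|_Y+|u|_{5/2}+|\nabla u^\pm|_{3/2}\le C\|u\|_X,\\
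&\|u\|_{L^\infty(\mathcal O)}+|u|_{3/2}\le C\|u\|_{\rm loc}\le C\min(\|u\|_V,\|u\|_X),\\
&\|\nabla u\|_Y\le C\|u\|_V\le C(\|u\|_{\dot H^s}+\|u\|_X),
\end{aligned}\tag{2.1}$$
$$|u|_2+|\nabla u^\pm|_1\le C\|u\|_{L^2_Z(B_4)}^{1/4}\|u\|_X^{3/4}.\tag{2.2}$$
For the second line of (2.1), note that the trace of $u$ on each concentric sphere in $\mathcal O$ lies in $H^{3/2}\subset L^\infty$.

### The equations on a fixed domain

Write
$$\Gamma(t)=\{y_c(t)+r\omega\},\qquad r=(1+3\eta(t,\omega))^{1/3},\qquad \eta=\Pi\eta,\qquad a=\dot y_c .$$
The absence of degree $0$ is the volume constraint, and the absence of degree $1$ fixes $y_c$. By the implicit function theorem, every surface that is $H^3$-close to $S$ and encloses the right volume has this form.

Take $\varphi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and set
$$E\eta=\sum_l\varphi\big((l+1)(|x|-1)\big)\eta_l(\omega),\qquad \Phi(x)=(1+3E\eta)^{1/3}x .$$
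The map $E:H^m(S)\to H^{m+1/2}(\mathbb R^3)$ is bounded for $m\geq 0$. The function $E\eta$ is supported in $\mathcal O$, and its radial derivatives vanish on $S$. We always take $|\eta|_3$ small, so that $\Phi$ is a diffeomorphism.

As in Beale [2], we use the Piola transform. Put
$$F=\nabla\Phi,\qquad A=F/\det F,\qquad v(y_c+\Phi)=Au,\qquad G=\nabla(Au)F^{-1},$$
where $(\nabla u)_{ij}=\partial_ju_i$. On $S$ put $N=A^{-T}\omega=r^2\omega-r\nabla_Sr$. Then $\operatorname{div}u=0$ and $[u]=0$. The kinematic condition reads $\partial_t\eta=u\cdot\omega-a\cdot N$, and its degree one part gives
$$a=a(u,\eta)=\Big(\int_S\omega N^T\Big)^{-1}\int_S(u\cdot\omega)\,\omega .$$

Pull back the pressure and subtract $2+\gamma y_{c,3}$ from its inner part. Multiply the momentum equation by $F^T$ and the stress condition by $A^T$. For $U=(u,p,\eta)$, problem (1.1) becomes
$$\mathcal F(U)+\big(\mathcal J(U)+\mathcal C(U),\,0,\,\partial_t\eta\big)=0,\tag{2.3}$$
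where
$$\mathcal F(U)=\begin{pmatrix}-\mu A^T\operatorname{div}(GA^{-T})+\nabla p\\ A^T[\mu(G+G^T)]N-[p]\omega+(\kappa-2+\gamma r\omega_3)\omega\\ -u\cdot\omega+a\cdot N\end{pmatrix},$$
$$\mathcal J(U)=\varepsilon\rho F^T\big(\partial_t(Au)-G\,\partial_t\Phi\big),\qquad \mathcal C(U)=\varepsilon\rho F^TG(Au-a).$$
The third component of $\mathcal F$ has no part of degree $0$ or $1$. We identify a bulk force $f$ with $(f,0,0)$.

A *strong solution* on $[0,T]$ is a solution of (2.3) with
$$U\in L^2(\mathcal X),\quad (u,\eta)\in C(V\times H^3_*),\quad \partial_t(u,\eta)\in L^2(Y\times H^{5/2}_*),\quad [p]\in H^{1/4}(H^1(S)).$$

The Hadamard–Rybczynski solution $U^0=(u^0,p^0,0)$ of $\mathcal F(U^0)=0$ is recalled in Section 5. Its velocity is
$$a^0=-\frac{2(\lambda+1)}{3(3\lambda+2)}\,\gamma e_3 .$$

### Statements

**Theorem A.** *Let $M\ge1$, $0<s<1/4$ and $s<s'<1/2$. There are $\alpha_0,\delta,C>0$ such that the following holds whenever*
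$$\varrho,\lambda\in[M^{-1},M],\qquad 0<\varepsilon\le M,\qquad 0<|\gamma|\le M,\qquad \alpha=\varepsilon|\gamma|\le\alpha_0 .$$

*(a) There is an axisymmetric steady solution $U_*=(u_*,p_*,\eta_*)$ of (2.3), with vertical velocity $a_*\neq 0$, such that*
$$\|U_*-U^0\|_{\mathcal X^s}+|a_*-a^0|\le C\alpha^{s+1/2}|\gamma|,\qquad \|u_*\|_{V^s}\le C\alpha^{s-1/2}|\gamma| .\tag{2.4}$$

*(b) Put $d_s(t)=\|u(t)-u_*\|_{V^s}+\varepsilon^{-1/2}|\eta(t)-\eta_*|_3$. All initial data in $V^s\times H^3_*$ with $d_s(0)\le\delta$ give rise to a unique global strong solution. It satisfies $d_s(t)\to0$ as $t\to\infty$, and*
$$\sup_{t\ge0}d_s(t)+\varepsilon^{-1/2}\|U-U_*\|_{L^2(0,\infty;\mathcal X^s)}\le Cd_s(0),\tag{2.5}$$
$$d_{s'}(t)+|a(t)-a_*|\le C(1+t)^{-(s'-s)/2}d_s(0).\tag{2.6}$$
*In particular, there is no other steady strong solution within distance $\delta$ of $U_*$.*

*(c) If also $|\gamma|\le M\varepsilon$, then (b) applies to all data with $\|u(0)\|_{V^s}+\varepsilon^{-1/2}|\eta(0)|_3\le\delta/2$. This includes the spherical drop released from rest.*

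All the hypotheses, including that of (c), hold in the regime of [7]. They also hold for any two fixed liquids of different densities when $R_0$ is small, because $\varepsilon\propto R_0$ and $\gamma\propto R_0^2$.

**Theorem B.** *Let $M\ge1$ and $0<s<1/2$. There are $\gamma_0,C>0$ with the following property. If*
$$\varrho,\lambda\in[M^{-1},M],\qquad 0<\alpha\le M,\qquad 0<|\gamma|\le\gamma_0,$$
*then (2.3) has an axisymmetric steady solution with $\gamma a_3<0$ and*
$$\|\nabla u\|_2+\|u\|_{X}+\|\nabla p\|_2+|\eta|_{7/2}\le C|\gamma| .$$

There is no bound on $\varepsilon$ in Theorem B.

Below, $C$ and $c$ depend only on $M,s,s'$. Except in Section 7 and in the proofs of (2.6) and (c), the exponent $s\in(0,1/2)$ is arbitrary. We complexify all spaces when convenient.

## 3. The linear problem with a fixed interface

We use the classical local regularity of the two-phase Stokes system (tangential difference quotients; see also [15]). Suppose a solenoidal $u\in H^1(B_3)$ is a weak solution of $-\mu\Delta u+\nabla p=f$, $[T]\omega=g$. Then
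$$\|(\nabla^2u,\nabla p)\|_{L^2(B_2)}\le C\big(\|f\|_{L^2(B_3)}+|g|_{1/2}+\|u\|_{H^1(B_3)}\big).$$
For a solution $u\in\dot H^1(\mathbb R^3)$, add the interior estimates for $u$ minus its mean on small balls covering $\mathbb R^3\setminus B_2$. This gives
$$\|\nabla^2u\|_2+\|\nabla p\|_2\le C(\|f\|_2+|g|_{1/2}+\|\nabla u\|_2).\tag{3.1}$$

**Lemma 1.** *Let $\operatorname{Re}\zeta\ge0$, $b\in[-1,1]$, $f\in Y$ and $g\in H^{3/2}(S)^3$. The problem*
$$(\rho\zeta-b\partial_3)u-\mu\Delta u+\nabla p=f,\qquad [T(u,p)]\omega=g\tag{3.2}$$
*has a unique solution in $X\times P$, and*
$$\begin{aligned}\|(u,p)\|_\zeta&:=\|u\|_X+\|(\zeta-b\partial_3)u\|_Y+\|p\|_P+|\zeta|^{1/4}|[p]|_1\\&\le C\big(\|f\|_Y+|g|_{3/2}+|\zeta|^{1/4}|g|_1\big).\end{aligned}\tag{3.3}$$
*With $\ell=f+g\delta_S$ and $\varpi(\xi)=\zeta-ib\xi_3+|\xi|^2$, it satisfies*
$$\hat u=\widehat{\mathbb P\ell'}/\varpi,\qquad \ell'=\ell-\zeta(\rho-1)u+2\operatorname{div}((\mu-1)Du),\tag{3.4}$$
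*where the divergence is distributional. If $f$ has compact support, then $u\in\dot H^1$ and*
$$2\int\mu|Du|^2\le\operatorname{Re}\langle\ell,u\rangle,\qquad \|\nabla u\|_2+\frac{\|(\zeta-b\partial_3)u\|_{\dot H^{-1}\cap L^2}}{1+|\zeta|}\le C\|\ell\|_{\dot H^{-1}}.\tag{3.5}$$

*Proof.* We first work at "level zero", meaning that the $Z$-derivatives are omitted and all Sobolev indices on $S$ are lowered by one.

*Step 1: uniqueness.* Testing (3.2) with solenoidal test fields gives (3.4). Note that $|\varpi|\ge\max(|\xi|^2,|\zeta-ib\xi_3|)$. If $f$ has compact support, then $\ell'\in\dot H^{-1}$. Hence $u\in\dot H^1$ and $\|(\zeta-b\partial_3)u\|_{\dot H^{-1}}\le\|\ell'\|_{\dot H^{-1}}$.

By density we may now test with $u$. Since $\operatorname{Re}\langle(\rho\zeta-b\partial_3)u,u\rangle\ge0$, we get the first inequality in (3.5), and then the bounds in $\dot H^1$ and $\dot H^{-1}$. For the $L^2$ bound, use the $\dot H^{-1}$ bound on $|\xi|\le1$ and the bound for $\nabla u$ on $|\xi|\ge1$. Uniqueness follows.

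*Step 2: existence at level zero.* Let $\mathcal D$ be the level zero norm of the data. We may assume $\operatorname{Re}\zeta>0$, since the estimates are uniform and pass to weak limits.

The whole-space solution $\widehat{\mathbb Pf}/\varpi$, with pressure gradient $f-\mathbb Pf$, satisfies the required bounds. Subtract it. By the level zero version of (2.2), the new data have norm at most $C\mathcal D$, and the new $f$ is supported in $\overline B_1$.

The Lax–Milgram lemma gives a solenoidal weak solution $u\in H^1$ with $\|\nabla u\|_2\le C\mathcal D$. It satisfies
$$\zeta\int\rho|u|^2+2\int\mu|Du|^2=\int(f+b\partial_3u)\cdot\bar u+\int_Sg\cdot\bar u .$$
Take moduli, multiply by $|\zeta|$, and use $|u|_0^2\le2\|u\|_2\|\nabla u\|_2$. For $I=|\zeta|\|u\|_2+|\zeta|^{1/2}\|\nabla u\|_2$ this gives $I^2\le C\mathcal DI$.

Now (3.1) bounds $\nabla^2u$ in $L^2$, and hence $\nabla u$ in $H^s$. Also $\|\ell'\|_{\dot H^{-1}}\le C\mathcal D$, so $(\zeta-b\partial_3)u$ is bounded in $\dot H^{-1}\cap L^2\subset\dot H^{s-1}$. The equations and (2.2) bound $\nabla p$ and $[p]$.

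*Step 3: tangential regularity.* Let $\phi_\theta$ be the flow of one of the fields $Z$. Put $u_\theta=(\nabla\phi_\theta)^{-1}u\circ\phi_\theta$, define $f_\theta$ and $g_\theta$ in the same way, and put $p_\theta=p\circ\phi_\theta$.

The flow preserves volume and is a rotation near $S$. Thus $u_\theta$ is solenoidal, and $(u_\theta,p_\theta)$ solves (3.2) with data $(f_\theta+r_\theta,g_\theta)$. The error $r_\theta$ is supported in $B_4$ and contains no term with $\zeta$, and $\|r_\theta\|_2\le C|\theta|\mathcal D$. Apply the level zero estimate to $\theta^{-1}(u_\theta-u,p_\theta-p)$ and let $\theta\to0$. This proves (3.3). ∎

## 4. The nonlinear terms

For a coefficient $c$ supported in $\mathcal O$ we have
$$\begin{gathered}\|cf\|_{L^2_Z}\le C\|c\|_{H^{5/2}}\|f\|_{L^2_Z(\mathcal O)},\qquad \|c\nabla u\|_{L^2_Z}\le C\|c\|_{H^{3/2}}\|u\|_X,\\ \|cu\|_{L^2_Z}\le C\|c\|_{H^1}\|u\|_{\rm loc}.\end{gathered}\tag{4.1}$$
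For the first inequality, the trace of $c$ on each concentric sphere lies in $H^2$, which multiplies $H^1$. The second follows from $c,\nabla c\in L^3$ and (2.1). The third follows from $u\in L^\infty(\mathcal O)$ and $c,Zu\in L^6$.

Let $\Theta$ denote any function of $(x,E\eta,\nabla E\eta)$ that is smooth in $x$ and analytic in the other variables near zero. On $S$, let $\Xi$ denote any expression $\Theta\nabla_S^2\eta+\Theta$. Suppressing finite sums, we have
$$\mathcal F(U)=\begin{pmatrix}-\mu\Delta u+\nabla p+\mu(c_2\nabla^2u+c_1\nabla u+c_0u)\\ -[p]\omega+\Theta\nabla u^\pm+\Xi u+\Xi\\ -u\cdot\omega+\tilde N(\eta)\cdot\int_S(u\cdot\omega)\omega\end{pmatrix}.\tag{4.2}$$
Here $\tilde N=(\int_S\omega N^T)^{-T}N$, and
$$c_2=\Theta,\qquad c_1=\Theta\nabla\Theta,\qquad c_0=\Theta\nabla(\Theta\nabla\Theta).$$
The $c_j$ are supported in $\mathcal O$ and vanish for $\eta=0$. Note that the pressure enters linearly, with coefficients independent of $\eta$.

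By the Sobolev product rules, $\eta\mapsto c_j$ is holomorphic from a small ball of $H^{7/2}_*$ into $H^{j+1}$. Also $H^{3/2}(S)$ is an algebra. So (2.1) and (4.1) show that
$$\mathcal F:\{U\in\mathcal X:|\eta|_{7/2}<c\}\to\mathcal Y$$
is holomorphic and bounded on bounded sets.

Next write
$$\mathcal C(U)=\varepsilon\{\nabla u\,(u-a)+\mathcal B_\eta(u,u)\},$$
where, with $\tilde a=a(\tilde u,\eta)$,
$$\mathcal B_\eta(u,\tilde u)=\rho F^T\nabla(Au)F^{-1}(A\tilde u-\tilde a)-\nabla u\,(\tilde u-\tilde a).$$
The bilinear expression $\mathcal B_\eta$ is supported in $B_2$. We have
$$\begin{aligned}
\|\nabla u\,\tilde u\|_Y&\le C\min(\|u\|_X\|\tilde u\|_V,\ \|u\|_V\|\tilde u\|_X),\\
\|\mathcal B_\eta(u,\tilde u)\|_Y&\le C\min(\|u\|_X\|\tilde u\|_{\rm loc},\ \|u\|_{\rm loc}\|\tilde u\|_X).
\end{aligned}\tag{4.3}$$
The $\dot H^{s-1}$ bound follows from $\nabla u\,\tilde u=\operatorname{div}(u\otimes\tilde u)$ and $\dot H^{1/2}\cdot\dot H^{1+s}\subset\dot H^s$. The $L^2_Z$ bounds follow from (2.1), (4.1), and Hölder's inequality in the forms $L^3\cdot L^6$ and $L^2\cdot L^\infty$.

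The second estimate needs only $|\eta|_3\le c$, and $\mathcal B_\eta$ is holomorphic in $\eta\in H^3_*$. By Cauchy's estimate, $\mathcal B_\eta-\mathcal B_{\tilde\eta}$ obeys the same bound with the extra factor $|\eta-\tilde\eta|_3$.

## 5. Linear stability of the Hadamard–Rybczynski drop

### Explicit Stokes flows

Let $\psi$ be a real spherical harmonic of degree $l\ge1$. Let $w_\psi$ solve (3.2) with $\zeta=b=0$, no bulk force, and $g=\psi\omega$. It has Lamb's form [10]
$$w_\psi=\phi(|x|)\psi\omega+\frac{|x|\phi'+2\phi}{l(l+1)}\nabla_S\psi .$$
Here $\phi$ is a combination of $|x|^{l-1},|x|^{l+1}$ inside and of $|x|^{-l},|x|^{-l-2}$ outside. With $\phi_0=\phi(1)$ and $\phi_1=\phi'(1)$, the inner traction $T\omega$ on $S$ equals
$$\lambda\frac{(2l+3)(l-1)\phi_0-3\phi_1}{l}\,\psi\omega+\lambda\frac{(2l+1)\phi_1+(l-1)\phi_0}{l(l+1)}\,\nabla_S\psi .$$
The outer traction is obtained by replacing $(\lambda,l)$ with $(1,-l-1)$.

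The jump conditions give $\phi_0=m_l$ and $\phi_1=-n_lm_l$, where
$$n_l=\frac{\lambda(l-1)+l+2}{(2l+1)(\lambda+1)},\qquad m_l=\frac{l(l+1)(2l+1)(\lambda+1)}{\mathsf a_l\mathsf b_l},$$
$$\mathsf a_l=2(l^2-1)\lambda+2l^2+1,\qquad \mathsf b_l=(2l^2+4l+3)\lambda+2l(l+2).$$
Let $t_\psi$ be the tangential traction. On $S$ we get
$$\begin{gathered}w_\psi=m_l\Big(\psi\omega+\frac{2-n_l}{l(l+1)}\nabla_S\psi\Big),\qquad \operatorname{div}_Sw_\psi=n_lm_l\psi,\\ t_\psi=-\frac{3\lambda m_l}{(\lambda+1)l(l+1)}\nabla_S\psi .\end{gathered}\tag{5.1}$$

The Hadamard–Rybczynski flow is $u^0=-\gamma w_{\omega_3}$. Put
$$\beta=\frac{\gamma}{3(3\lambda+2)}.$$
By (5.1), $u^0=a^0+\beta\nabla_S\omega_3$ on $S$, and the tangential traction is $3\lambda\beta\nabla_S\omega_3$. In particular $\mathcal F(U^0)=0$.

### The linearized operator

Write $\mathcal F(U)=\Lambda(U-U^0)+\mathcal Q(U)$ with $\Lambda=D\mathcal F(U^0)$. By Section 4, near $U^0$,
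$$\|\mathcal Q(U)\|_{\mathcal Y}\le C\|U-U^0\|_{\mathcal X}^2,\qquad \|D\mathcal Q(U)\|\le C\|U-U^0\|_{\mathcal X}.\tag{5.2}$$
The remainder $\mathcal Q$ does not depend on $p$, and its first component is supported in $\mathcal O$. Moreover
$$\Lambda(u,p,h)=\begin{pmatrix}-\mu\Delta u+\nabla p+\gamma K_1h\\ [T(u,p)]\omega-(\Delta_S+2)h\,\omega+\gamma K_2h\\ -\Pi(u\cdot\omega)+\gamma K_3h\end{pmatrix}.$$
Here $K_1h$ is a third order operator with piecewise smooth coefficients applied to $Eh$. The operators $K_2$ and $K_3$ have order two and one on $S$. All three depend only on $\lambda$, and continuously.

Given $h\in H^{7/2}_*$, solve (3.2) with
$$f=-\gamma K_1h,\qquad g=(\Delta_S+2)h\,\omega-\gamma K_2h,\tag{5.3}$$
and define
$$\mathcal A_{\zeta,b}h=\Pi(u\cdot\omega)-\gamma K_3h\in H^{5/2}_*,\qquad \mathcal A=\mathcal A_{0,0}.$$
Thus $\partial_th=\mathcal Ah$ is the linearized problem for $\varepsilon=0$.

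**Proposition 2.** *We have $(\mathcal Ah)_l=-(l-1)(l+2)m_lh_l+\beta(\mathcal Gh)_l$. The operator $\mathcal G$ is independent of $\gamma$, and it is skew-symmetric for an inner product equivalent to that of $H^{-1}_*$. For $|\gamma|\le M$ and $\operatorname{Re}z\ge0$, the map $z-\mathcal A:H^{7/2}_*\to H^{5/2}_*$ is invertible, and*
$$\mathcal E_z(h):=|h|_{7/2}+|z||h|_{5/2}\le C|(z-\mathcal A)h|_{5/2}.\tag{5.4}$$

*Proof. Step 1: Eulerian form.* Let $h$ be smooth, and let $(u,p)$ solve (3.2), (5.3) with $\zeta=b=0$. Continue the two branches of $(u^0,p^0)$ analytically across $S$. Their pull-backs solve the transformed Stokes equations for every small $\eta$. Subtract from $(u,p)$ the derivative of these pull-backs in the direction $h$.

The result $(u',p')$ solves the homogeneous Stokes equations on both sides of $S$. It satisfies the linearization of the interface conditions in (1.1) under the normal displacement $h$. With $\Sigma=T(u^0,p^0)+\gamma x_3\mathbf 1_{B_1}I$, these conditions are
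$$[u']=-h[\partial_ru^0],\qquad [T(u',p')]\omega+h[\partial_r\Sigma]\omega-[\Sigma]\nabla_Sh=(\Delta_S+2)h\,\omega,$$
where $\partial_r$ is the radial derivative. Linearizing $(v-a)\cdot N$ gives
$$\mathcal Ah=\Pi\big(u'\cdot\omega-\beta\operatorname{div}_S(h\nabla_S\omega_3)\big).$$

We compute the jumps. Since $u^0$ is continuous and solenoidal, $[\partial_ru^0]$ is tangential. Continuity of the tangential traction then gives
$$[\partial_ru^0]=-3(\lambda-1)\beta\nabla_S\omega_3 .$$
Put $I_S=I-\omega\otimes\omega$. On both sides of $S$, the tangential block of $Du^0$ is $-\beta\omega_3I_S$, and $\omega\cdot Du^0\omega=2\beta\omega_3$. As $[\Sigma]\omega=0$, it follows that
$$[\Sigma]=-6(\lambda-1)\beta\omega_3I_S .$$
Finally, $[\operatorname{div}\Sigma]=\gamma e_3$ gives $[\partial_r\Sigma]\omega=\gamma e_3-\operatorname{div}_S[\Sigma]$. Therefore
$$[u']=3(\lambda-1)\beta h\nabla_S\omega_3,\qquad [T(u',p')]\omega=(\Delta_S+2)h\,\omega+\operatorname{div}_S(h[\Sigma])-\gamma he_3 .$$

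*Step 2: the matrix of $\mathcal A$.* Green's formula for $u'$ and $w_\psi$ in the two phases gives
$$\int_S\psi\,u'\cdot\omega=\int_S[T(u',p')]\omega\cdot w_\psi-\int_St_\psi\cdot[u'].$$
Integrate by parts on $S$ and insert (5.1). For $l\ge2$ we obtain
$$\int_S\psi\,\mathcal Ah=-(l-1)(l+2)m_l\int_S\psi h+\beta\int_Sh\,\big(\mathsf P_l\,\omega_3\psi+\mathsf Q_l\,\nabla_S\omega_3\cdot\nabla_S\psi\big),$$
where
$$\begin{aligned}
\mathsf P_l&=m_l\big(6(\lambda-1)n_l-3(3\lambda+2)\big)\\
&=-\frac{3l(l+1)}{\mathsf a_l\mathsf b_l}\big((4l+5)\lambda^2+(10l-1)\lambda+6l+6\big),\\
\mathsf Q_l&=1+\frac{m_l}{l(l+1)}\Big(\frac{9\lambda(\lambda-1)}{\lambda+1}-3(3\lambda+2)(2-n_l)\Big)\\
&=1-\frac{9}{\mathsf a_l\mathsf b_l}\big((l+2)\lambda^2+(7l+3)\lambda+2l\big).
\end{aligned}$$

Write $\omega_3\psi=\psi_++\psi_-$, with $\psi_\pm$ of degree $l\pm1$. Applying $\Delta_S$ shows that $\nabla_S\omega_3\cdot\nabla_S\psi=-l\psi_++(l+1)\psi_-$. Hence
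$$(\mathcal Gh)_l=\mathsf q_l\,(\omega_3h_{l-1})_l-\mathsf p_l\,(\omega_3h_{l+1})_l,$$
where $\mathsf p_l=l\mathsf Q_l-\mathsf P_l$ and $\mathsf q_l=\mathsf P_l+(l+1)\mathsf Q_l$. Expanding in $\lambda$,
$$\frac{\mathsf a_l\mathsf b_l\mathsf q_l}{l+1}=(l^2-4)\big((4l^2+8l+6)\lambda^2+(8l^2+16l+6)\lambda+4l^2+8l\big).$$
The last bracket equals $2(\lambda+1)\mathsf b_l$, so
$$\mathsf q_l=\frac{2(\lambda+1)(l+1)(l^2-4)}{\mathsf a_l}.$$
(The identity $\mathsf q_2=0$ reflects translation invariance.)

Thus $\mathsf q_l>0$ for $l\ge3$. For $l\ge2$ we have $\mathsf P_l<0\le\mathsf q_l$. This forces $\mathsf Q_l>0$, and hence $\mathsf p_l>0$. Moreover
$$\mathsf p_l=l+O(l^{-1}),\qquad \mathsf q_l=l+1+O(l^{-1}),\qquad (l-1)(l+2)m_l\simeq l .$$

*Step 3: symmetrization.* For real weights $\nu_l=O(l^6)$ and $h\in H^{7/2}_*$,
$$\operatorname{Re}\sum_{l\ge2}\nu_l\langle(\mathcal Gh)_l,h_l\rangle=\sum_{l\ge2}(\nu_{l+1}\mathsf q_{l+1}-\nu_l\mathsf p_l)\operatorname{Re}\langle\omega_3h_l,h_{l+1}\rangle .\tag{5.5}$$
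Choose $\nu_2=1$ and $\nu_{l+1}=\nu_l\mathsf p_l/\mathsf q_{l+1}>0$. Then (5.5) vanishes. Since $\mathsf p_l/\mathsf q_{l+1}=\frac{l}{l+2}(1+O(l^{-2}))$, we have $\nu_l\simeq l^{-2}$. This proves the skew-symmetry.

Let $k=(z-\mathcal A)h$. Pairing with $h$ in this inner product gives $|h|_{-1/2}\le C|k|_{-1}$. For the weights $\nu_l=l^6$, the right side of (5.5) is $O(|h|_3^2)$, so
$$|h|_{7/2}^2\le C|h|_3^2+C|k|_{5/2}|h|_{7/2}.$$
Interpolation gives $|h|_{7/2}\le C|k|_{5/2}$, and the equation then bounds $|z||h|_{5/2}$. Invertibility follows by the method of continuity from the diagonal case $\gamma=0$. ∎

## 6. The linearized problem with inertia

Define
$$L_z(u,p,h)=\Lambda(u,p,h)+\big((\varepsilon\rho z-b\partial_3)u,\ 0,\ zh\big).$$

**Proposition 3.** *There is $\delta_1>0$ with the following property. Let $0\le\varepsilon\le M$, $|\gamma|\le M$, $\varepsilon|\gamma|+|b|\le\delta_1$ and $\operatorname{Re}z\ge0$. For every $(f,g,k)\in\mathcal Y$, the equation $L_z(u,p,h)=(f,g,k)$ has a unique solution in $\mathcal X$, and*
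$$\|(u,p)\|_{\varepsilon z}+\mathcal E_z(h)\le C\big(\|(f,g,k)\|_{\mathcal Y}+|\varepsilon z|^{1/4}|g|_1\big).$$

*Proof.* Put $\zeta=\varepsilon z$. By Lemma 1 we may assume $f=g=0$. The problem is then $(z-\mathcal A_{\zeta,b})h=k$, with $(u,p)$ given by (3.2), (5.3). By (3.3) and interpolation,
$$\|(u,p)\|_\zeta\le C(|h|_{7/2}+|\zeta|^{1/4}|h|_3)\le C\mathcal E_z(h).\tag{6.1}$$

One integration by parts on each side of $S$ shows that the data (5.3) satisfy $\|\ell\|_{\dot H^{-1}}\le C|h|_2$. So (3.5) gives
$$\|\nabla u\|_2+|\mathcal A_{\zeta,b}h|_0\le C|h|_2.\tag{6.2}$$
Since $\|u\|_{L^2_Z(B_4)}\le C\|\nabla u\|_2$, it also gives
$$\|(\rho\zeta-b\partial_3)u\|_Y\le C(1+|\zeta|)|h|_2+C|b|\,\|u\|_X .$$

The difference of the solutions for the parameters $(\zeta,b)$ and $(0,0)$ solves (3.2) for the parameters $(0,0)$, with data $(-(\rho\zeta-b\partial_3)u,0)$. Hence
$$|(\mathcal A_{\zeta,b}-\mathcal A)h|_{5/2}\le C(1+|z|)|h|_2+C|b|\,\mathcal E_z(h).$$
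For small $b$ and $0\le\theta\le1$, estimate (5.4) now yields
$$\mathcal E_z(h)\le C\big|\big(z-\mathcal A-\theta(\mathcal A_{\zeta,b}-\mathcal A)\big)h\big|_{5/2}+C(1+|z|)|h|_2 .$$
These operators are therefore semi-Fredholm. They have index zero, because the one with $\theta=0$ is invertible.

Take $\theta=1$. By (6.2), $|z||h|_0\le|k|_0+C|h|_2$. Interpolate $|z||h|_2$ between $|z||h|_0$ and $|z||h|_{5/2}$, and then $|h|_2$ between $|h|_0$ and $|h|_{7/2}$. We obtain
$$\mathcal E_z(h)\le C(|k|_{5/2}+|h|_0).\tag{6.3}$$

It remains to prove $|h|_0\le C|k|_{5/2}$ when $\delta_1$ is small. If this fails, there is a sequence of parameters and solutions with
$$\varepsilon_n|\gamma_n|+|b_n|\to0,\qquad |h^{(n)}|_0=1,\qquad |k^{(n)}|_{5/2}\to0 .$$
By (6.3), $z_n$ is bounded and $h^{(n)}$ is bounded in $H^{7/2}$. Using (6.1), pass to a subsequence along which all parameters converge and the solutions converge weakly. The limit satisfies
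$$zh=\mathcal A_{\varepsilon z,0}h,\qquad |h|_0=1,\qquad \varepsilon\gamma=0 .$$

If $\varepsilon=0$, this contradicts Proposition 2. If $\gamma=0$, then $zh=\Pi(u\cdot\omega)$, and (3.5) gives
$$2\int\mu|Du|^2\le\operatorname{Re}z\int_S\bar h\,(\Delta_S+2)h\le0 .$$
Then $u=0$ and $p$ is piecewise constant. So $(\Delta_S+2)h$ is constant, which forces $h=0$. This is again a contradiction. ∎

Taking $z=b=\varepsilon=0$ shows that $\Lambda:\mathcal X\to\mathcal Y$ is invertible, uniformly for $|\gamma|\le M$.

## 7. The steady drop: proof of Theorem A(a)

Here $0<s<1/4$. We work with real axisymmetric fields. All our operators preserve this class, and in it $a$ is vertical. Put $b=\varepsilon a^0_3$, so that $|b|\simeq\alpha$, and set
$$|||U|||=\|U\|_{\mathcal X}+\alpha^{1/2}\|u\|_{\dot H^s}.$$
Thus $\|u\|_V\le C\alpha^{-1/2}|||U|||$.

For $\varpi=|\xi|^2-ib\xi_3$, scaling gives
$$\big\||\xi|^s/\varpi\big\|_2=C|b|^{s-1/2},\qquad \big\||\xi|^{1+s}/\varpi\big\|_4=C|b|^{s-1/4}.\tag{7.1}$$
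The constants are finite. Indeed, for $b=1$ the radial integrands behave like $|\xi|^{2s-1}$ and $|\xi|^{4s-1}$ at zero, and like $|\xi|^{2s-2}$ and $|\xi|^{4s-2}$ at infinity.

Let $U=L_0^{-1}(f+f_c,g,k)$, with $f_c$ supported in $B_2$. In (3.4), $\ell'-f$ is supported in $\overline B_2$. Its Fourier transform on $|\xi|\le1$ is therefore bounded by the norm of the data. On $|\xi|\ge1$ we use $\|u\|_X$. By Proposition 3 and (7.1),
$$\|u\|_{\dot H^s}\le\big\||\xi|^s\hat f/\varpi\big\|_2+C\alpha^{s-1/2}\big(\|f\|_Y+\|(f_c,g,k)\|_{\mathcal Y}\big).\tag{7.2}$$
This has three consequences:
$$\begin{aligned}
|||L_0^{-1}(f_c,g,k)|||&\le C\|(f_c,g,k)\|_{\mathcal Y},\\
|||L_0^{-1}(\nabla u\,\tilde u)|||&\le C\alpha^{s-3/4}\,|||U|||\;|||\tilde U|||,\\
|||L_0^{-1}(\partial_3u)|||&\le C\alpha^{-1/2}\|u\|_V .
\end{aligned}\tag{7.3}$$
For the second, use (4.3), (7.1) and $V\subset\dot H^{3/8}\subset L^{8/3}$, which gives $\|\widehat{u\otimes\tilde u}\|_4\le C\|u\|_V\|\tilde u\|_V$. For the third, use $|\xi_3/\varpi|\le|b|^{-1}$.

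Since $\Lambda U^0=(0,-\gamma\omega_3\omega,0)$, the element $U^1=L_0^{-1}\Lambda U^0$ satisfies
$$\|U^1\|_{\mathcal X}\le C|\gamma|,\qquad \|u^1\|_V\le C\alpha^{s-1/2}|\gamma| .$$
From $\Lambda(U^1-U^0)=b\partial_3u^1$ we get $\|U^1-U^0\|_{\mathcal X}\le C\alpha^{s+1/2}|\gamma|$.

The steady equation is the fixed point problem
$$U=\mathcal M(U):=U^1-L_0^{-1}\big\{\mathcal Q(U)+\varepsilon\nabla u\,u-\varepsilon(a_3-a^0_3)\partial_3u+\varepsilon\mathcal B_\eta(u,u)\big\}.$$
On the ball $|||U-U^1|||\le\alpha^s|\gamma|$ we have
$$|||U|||\le C|\gamma|,\qquad \|U-U^0\|_{\mathcal X}+|a-a^0|\le C\alpha^s|\gamma|,\qquad \|u\|_V\le C\alpha^{s-1/2}|\gamma| .$$
By (4.3), (5.2) and (7.3), the four terms contribute Lipschitz constants $C\alpha^s$, $C\alpha^{s+1/4}$, $C\alpha^s$ and $C\alpha$, respectively. The same estimates, with the sharper bound on $U^1-U^0$, give
$$|||\mathcal M(U^1)-U^1|||\le C\alpha^{s+1/4}|\gamma| .$$
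For small $\alpha$, the map $\mathcal M$ is thus a contraction of the ball. Let $U_*$ be its fixed point.

Finally, $\Lambda(U_*-U^0)=-\mathcal Q(U_*)-\mathcal C(U_*)$, and
$$\|\mathcal C(U_*)\|_Y\le C\varepsilon|\gamma|\,\|u_*\|_V\le C\alpha^{s+1/2}|\gamma| .$$
Absorbing $\mathcal Q(U_*)$ by (5.2) proves (2.4). ∎

## 8. Stability: proof of Theorem A(b), (c)

From now on $b=\varepsilon a_{*,3}$ and $D_t=\varepsilon\partial_t-b\partial_3$. We use only the following consequence of (2.4):
$$\|U_*-U^0\|_{\mathcal X}+\varepsilon\|u_*\|_V+|b|\le C\alpha^{1/2}.\tag{8.1}$$
It holds for both exponents $s$ and $s'$. So Sections 8.1–8.3 apply to both.

### 8.1 Maximal regularity on the half-line

Time norms are taken over $(0,\infty)$. Put
$$\langle g\rangle_m^2=\varepsilon^{1/2}\iint\frac{|g(t)-g(t')|_m^2}{|t-t'|^{3/2}}\,dt\,dt',\qquad \|g\|_{\mathbb G}=\|g\|_{L^2H^{3/2}}+\langle g\rangle_1,$$
and $\mathbb F=L^2Y\times\mathbb G\times L^2H^{5/2}_*$. Let $\mathbb E$ be the space of $W=(w,q,h)$ with finite norm
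$$\|W\|_{\mathbb E}=\|W\|_{L^2\mathcal X}+\|D_tw\|_{L^2Y}+\langle[q]\rangle_1+\|\partial_th\|_{L^2H^{5/2}} .$$

**Lemma 4.** *If $W\in\mathbb E$, then $(w,h)$ is continuous with values in $V\times H^3_*$ and tends to $0$ there as $t\to\infty$. Moreover*
$$\varepsilon^{1/2}\|w\|_{L^\infty V}+\|h\|_{L^\infty H^3}+\|\varepsilon\partial_tw\|_{L^2L^2_Z(B_4)}+\langle w\rangle_2+\langle\nabla w^\pm\rangle_1+\langle h\rangle_3\le C\|W\|_{\mathbb E}.$$

*Proof.* The bound on $\varepsilon\partial_tw$ is immediate. Since $b$ is real,
$$\varepsilon|\hat w(t,\xi)|^2\le2\int_t^\infty|\hat w|\,|\widehat{D_tw}|\,dt' .$$
Integrate this against $|\xi|^{2s}$. Integrate the same inequality for $(1-\chi)w$ against $|\xi|^2$. To $\chi w$ and $Zw$ apply the embedding $L^2H^2\cap H^1L^2\subset C_0H^1$ on each side of $S$, in the time variable $t/\varepsilon$. This proves the assertions about $w$ in $V$.

Those about $h$ follow in the same way, using spherical harmonics. The three seminorms are bounded by even reflection in time, Plancherel's theorem, (2.2), and $|h|_3^2\le|h|_{5/2}|h|_{7/2}$. ∎

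In particular,
$$LW=\Lambda W+\big((\varepsilon\rho\partial_t-b\partial_3)w,\ 0,\ \partial_th\big)$$
defines a uniformly bounded operator $\mathbb E\to\mathbb F$.

**Proposition 5.** *For $H\in\mathbb F$ and $(w^{\rm in},h^{\rm in})\in V\times H^3_*$, there is a unique $W\in\mathbb E$ with $LW=H$ and these initial values. It satisfies*
$$\|W\|_{\mathbb E}\le C\big(\|H\|_{\mathbb F}+\varepsilon^{1/2}\|w^{\rm in}\|_V+|h^{\rm in}|_3\big).$$

*Proof.* Put
$$\tilde w=e^{t(\Delta+b\partial_3)/\varepsilon}w^{\rm in},\qquad \tilde h=\sum_le^{-lt}h^{\rm in}_l .$$
Then $\|\tilde w\|_{L^2(\dot H^{1+s}\cap\dot H^2)}\le C\varepsilon^{1/2}\|w^{\rm in}\|_V$. The function $Z\tilde w$ solves the same heat equation with drift, with initial value in $H^1$ and a commutator in $L^2L^2$ as its force. So $\nabla^2Z\tilde w$ obeys the same bound in $L^2L^2$. Hence $(\tilde w,0,\tilde h)$ satisfies the claimed estimate. Subtracting it, we may assume zero initial data.

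Extend $H=(f,g,k)$ by zero to $t<0$. By Hardy's inequality this is bounded for the $\dot H^{1/4}$ seminorm. The Laplace transforms $\hat H(z)$ and $(\varepsilon z)^{1/4}\hat g(z)$ therefore lie in the Hardy spaces of $\{\operatorname{Re}z>0\}$, with values in $\mathcal Y$ and $H^1(S)$ respectively.

For $\operatorname{Re}z>0$ and $w\in X$, the condition $(\varepsilon z-b\partial_3)w\in Y$ is equivalent to $w\in Y$. So $L_z$ has a fixed domain, and $L_z^{-1}\hat H(z)$ is holomorphic. By Proposition 3 and the Paley–Wiener theorem, it is the transform of a solution on the whole time axis that obeys the estimate and vanishes for $t<0$. Its initial values are zero by continuity in time.

Uniqueness follows by taking Laplace transforms. ∎

### 8.2 The nonlinear estimate

**Lemma 6.** *Let $\bar U\in\mathcal X$ be independent of time. If $\|\bar U-U^0\|_{\mathcal X}\le c$ and $\|W\|_{\mathbb E}\le c\varepsilon^{1/2}$, then*
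$$\|\mathcal F(\bar U+W)-\mathcal F(\bar U)\|_{\mathbb F}\le C\|W\|_{\mathbb E}.$$

*Proof.* By Lemma 4, $\|w\|_{L^\infty V}$ and $\|h\|_{L^\infty H^3}$ are small. A bar denotes the value of a coefficient at $\bar\eta$, and $\delta$ its increment from $\bar\eta$ to $\bar\eta+h$. We go through (4.2). The linear terms are bounded by the definition of $\mathbb E$.

*First component.* The tame product and composition estimates give, at each time,
$$\|\delta\Theta\|_{H^{5/2}}\le C|h|_3,\qquad \|\delta\Theta\|_{H^3}\le C|h|_{7/2}.$$
Hence $\|\delta c_j\|_{H^{j+1}}\le C|h|_{7/2}$ for $j=0,1,2$, and $\|\delta c_j\|_{H^{j+1/2}}\le C|h|_3$ for $j=1,2$. By (4.1),
$$\sum_j\|\bar c_j\nabla^jw+\delta c_j\nabla^j\bar u+\delta c_j\nabla^jw\|_{L^2_Z}\le C(1+|h|_3)\|w\|_X+C(1+\|w\|_V)|h|_{7/2}.$$
The right side is bounded in $L^2(0,\infty)$ by $C\|W\|_{\mathbb E}$.

*Second component.* On $S$, the increment $\delta\Theta$ is bounded by $C\|W\|_{\mathbb E}$ in $H^1(0,\infty;H^{3/2})$. So $\Theta(\bar\eta+h)$ is bounded and $\frac12$-Hölder in time with values in $H^{3/2}(S)$. As $H^{3/2}(S)$ multiplies both itself and $H^1(S)$, the function $\Theta(\bar\eta+h)$ is a multiplier of $\mathbb G$. Also
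$$\|\delta\Theta\,\bar g\|_{\mathbb G}\le C\|W\|_{\mathbb E}|\bar g|_{3/2}$$
for time-independent $\bar g$.

Together with Lemma 4, this bounds the increment of $\Theta\nabla u^\pm$ in $\mathbb G$, and it bounds $\delta\Xi$ in $\mathbb G\cap L^\infty H^1$. It also bounds $\bar\Xi w+\delta\Xi\,\bar u$ in $\mathbb G$. The remaining term satisfies
$$\|\delta\Xi\,w\|_{\mathbb G}\le C\|\delta\Xi\|_{\mathbb G}\|w\|_{L^\infty H^{3/2}(S)}+C\|\delta\Xi\|_{L^\infty H^1}\langle w\rangle_{3/2}\le C\|W\|_{\mathbb E}.$$

*Third component.* We have $|\delta\tilde N|_{5/2}\le C|h|_{7/2}$. So the increment is bounded in $H^{5/2}$ by $C\|w\|_X+C(1+\|w\|_V)|h|_{7/2}$. ∎

For $U=U_*+W$, equation (2.3) reads $LW+\mathcal N(W)=0$, where $\mathcal N=\mathcal N_1+\mathcal N_2$ and
$$\begin{aligned}
\mathcal N_1={}&\mathcal F(U_*+W)-\mathcal F(U_*)-\Lambda W,\\
\mathcal N_2={}&\varepsilon\rho\big\{(F^TA-I)\partial_tw+F^T(\partial_tA)u-F^TG\,\partial_t\Phi\big\}\\
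&+\varepsilon\big\{\nabla w\,u+\nabla u_*\,w-\nabla u\,(a-a_*)+\mathcal B_\eta(u,u)-\mathcal B_{\eta_*}(u_*,u_*)\big\}.
\end{aligned}$$

**Lemma 7.** *On the complex ball $\|W\|_{\mathbb E}<c\varepsilon^{1/2}$, the map $\mathcal N$ is holomorphic with values in $\mathbb F$, and*
$$\|\mathcal N(W)\|_{\mathbb F}\le C\big(\alpha^{1/2}+\varepsilon^{-1/2}\|W\|_{\mathbb E}\big)\|W\|_{\mathbb E}.$$

*Proof.* All the maps below are holomorphic after pairing with test functions. Local boundedness therefore implies holomorphy.

Put $\vartheta=\|U_*-U^0\|_{\mathcal X}+\varepsilon^{-1/2}\|W\|_{\mathbb E}$. By Lemma 6, the function
$$\tau\mapsto\tau^{-1}\big\{\mathcal F(U^0+\tau(U_*-U^0)+\tau W)-\mathcal F(U^0+\tau(U_*-U^0))\big\}$$
is holomorphic and bounded by $C\|W\|_{\mathbb E}$ on $|\tau|<c/\vartheta$. Its value at $0$ is $\Lambda W$. The Schwarz lemma at $\tau=1$ gives $\|\mathcal N_1\|_{\mathbb F}\le C\vartheta\|W\|_{\mathbb E}$.

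For $\mathcal N_2$ we note that
$$\|F^TA-I\|_{H^{5/2}}\le C|\eta|_3,\qquad \|\partial_tA\|_{H^1}+\|\partial_t\Phi\|_{H^{5/2}}\le C|\partial_th|_{5/2},$$
$$\|G\|_{L^2_Z(\mathcal O)}\le C\|u\|_V,\qquad |a-a_*|\le C(\|w\|_{\rm loc}+|h|_3).$$
By (2.1), (4.1) and (4.3), at each time,
$$\|\mathcal N_2\|_Y\le C|\eta|_3\|\varepsilon\partial_tw\|_{L^2_Z(\mathcal O)}+C\varepsilon\big(\|u_*\|_V+\|w\|_V\big)\big(\|w\|_X+|h|_3+|\partial_th|_{5/2}\big).$$
The term $\nabla u_*(a-a_*)$ is the displacement of the wake, and it is the reason we need $u_*\in\dot H^s$. Take the $L^2$ norm in time and use (8.1) and Lemma 4. ∎

### 8.3 Global existence, convergence and uniqueness

By Lemma 7 and Cauchy's estimate, $\mathcal N$ has Lipschitz constant $C(\alpha^{1/2}+\theta)$ on the ball $\|W\|_{\mathbb E}\le\theta\varepsilon^{1/2}$, for small $\theta$. Fix $\theta$ and $\alpha_0$ small, and then $\delta\ll\theta$.

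Given $W$ in this ball, solve $LW'=-\mathcal N(W)$ with the prescribed initial values. By Proposition 5, the map $W\mapsto W'$ is a contraction of the ball. Its fixed point is real and satisfies
$$\|W\|_{\mathbb E}\le C\varepsilon^{1/2}d_s(0).$$
Lemma 4 gives (2.5) and $d_s(t)\to0$. Since $\partial_3w\in L^\infty Y$, we have a strong solution on every finite interval.

For uniqueness, decrease $\delta$ so that the construction can be restarted from any point of the trajectory. It then suffices to show that another strong solution $\tilde U$ with the same data agrees with ours for a short time.

Follow $\tilde U-U_*$ on $(0,t_1)$, and continue it by the solution constructed from its value at $t_1$. The resulting solution lies in $\mathbb E$, with norm at most $C\varepsilon^{1/2}d_s(0)+o(1)$ as $t_1\to0$. Here we use that multiplication by $\mathbf 1_{(0,t_1)}$ is uniformly bounded on $H^{1/4}$ and tends strongly to zero. For small $t_1$ this solution lies in the ball, so it is the fixed point.

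### 8.4 The decay rate

For $t\le1$, (2.6) follows from (2.5). Let $t\ge1$. By (2.5) there is $t_0\in(0,t)$ with
$$\|W(t_0)\|_{\mathcal X^s}\le C(\varepsilon/t)^{1/2}d_s(0).$$
Interpolating between $\dot H^s$ and $\dot H^{1+s}$ gives
$$\|w(t_0)\|_{\dot H^{\theta}}\le Ct^{-(\theta-s)/2}d_s(0)\qquad\text{for }\theta=s'\text{ and }\theta=1 .$$
The remaining parts of $d_{s'}(t_0)$ are at most $Ct^{-1/2}d_s(0)$.

Now apply Section 8.3 with the exponent $s'$, starting at $t_0$. By uniqueness,
$$d_{s'}(t)\le Cd_{s'}(t_0)\le Ct^{-(s'-s)/2}d_s(0).$$
Since $|a-a_*|\le Cd_{s'}$, this proves (2.6).

### 8.5 Release from rest

If $|\gamma|\le M\varepsilon$, then (2.4) gives
$$\|u_*\|_{V^s}+\varepsilon^{-1/2}|\eta_*|_3\le C\big((|\gamma|/\varepsilon)^{1/2}+|\gamma|^{3/2}\big)\alpha^s\le C\alpha^s .$$
Decreasing $\alpha_0$ with $\delta$ fixed makes this at most $\delta/2$. This proves (c) and completes the proof of Theorem A. ∎

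## 9. Arbitrary Archimedes number: proof of Theorem B

We follow Leray's method of a priori bounds and degree, with a truncated convection term. The constants in Section 4, in (5.2), and in the bound for $\Lambda^{-1}$ do not involve $\varepsilon$.

### The truncated problem

For $R\ge2$ and a bounded solenoidal field $w$, put $\chi_R=\chi(\cdot/R)$ and
$$\mathcal T_Rw=\operatorname{curl}(\chi_R\Psi)=\chi_Rw+\nabla\chi_R\times\Psi,\qquad \Psi(x)=\int_0^1\theta\,w(\theta x)\times x\,d\theta .$$
This field is solenoidal, has compact support, and equals $w$ on $B_{3R}$. Also $\|\mathcal T_Rw\|_\infty\le C\|w\|_{L^\infty(B_{4R})}$, uniformly in $R$. Set
$$\mathcal C_R(U)=\varepsilon\{\nabla u\,\mathcal T_R(u-a)+\mathcal B_\eta(u,u)\}.$$

For $0\le\tau\le1$ consider $\mathcal F(U)+\tau\mathcal C_R(U)=0$, that is,
$$U=U^0-\Lambda^{-1}\mathcal Q(U)-\tau\Lambda^{-1}\mathcal C_R(U).\tag{9.1}$$
The right side does not depend on $p$. We regard (9.1) as a fixed point problem for real axisymmetric $(u,\eta)$ in the ball
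$$\|u\|_X+|\eta|_{7/2}\le K|\gamma| .\tag{9.2}$$
The constant $K$ will be large, and we assume $K^3|\gamma|\le1$. In this section $C$ is independent of $K$, $R$ and $\tau$.

By (5.2), $U^0-\Lambda^{-1}\mathcal Q$ is a strict contraction that maps the ball into its interior. The map $\mathcal C_R$ is continuous and compact into $Y$. Indeed, a bounded sequence has a subsequence along which $u$ and $Zu$ converge locally in $L^\infty\cap H^1$ and $\eta$ converges in $H^3$. Then $\nabla u\,\mathcal T_R(u-a)$ converges in $L^2_Z$ with support in a fixed ball, and (4.3) handles $\mathcal B_\eta$.

We use the degree for sums of a strict contraction and a compact map [5, §9]. It is homotopy invariant and equals one at $\tau=0$. So (9.1) has a solution for $\tau=1$, provided no solution lies on the boundary of (9.2).

### The a priori bound

Let $U$ solve (9.1) and satisfy (9.2).

*Step 1: energy.* By Lemma 1, $u\in\dot H^1$. In physical variables, the transporting field is solenoidal, compactly supported, and equal to $v-a$ near $\Gamma$. It is therefore tangent to $\Gamma$, and it contributes nothing when we test with $v$. Using $v\cdot n=a\cdot n$ and $\int_\Gamma\kappa n=0$, we obtain
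$$2\int\mu|Dv|^2=-\int_\Gamma(\kappa+\gamma y_3)\,a\cdot n=-\frac{4\pi}{3}\gamma a_3 .\tag{9.3}$$
Since $|a|\le C\|\nabla u\|_2\le C\|\nabla v\|_2$, it follows that $\|\nabla u\|_2+|a|\le C|\gamma|$.

*Step 2: the convection term.* Integration by parts gives
$$\|Z\nabla u\|_2^2\le\|\nabla u\|_2\|Z^2\nabla u\|_2\le CK\gamma^2 .$$
Combine this with (2.1), Hölder's inequality, and $\|f\|_\infty\le C\|f\|_6^{1/2}\|\nabla f\|_6^{1/2}$. We get
$$\|u\|_\infty+\|Zu\|_\infty+\|Z\nabla u\|_3\le CK^{3/4}|\gamma| .$$
Also $\|u\|_6\le C|\gamma|$. Hence $\nabla u\,\mathcal T_R(u-a)$ and $\mathcal B_0(u,u)=(\rho-1)\nabla u\,(u-a(u,0))$ have $L^2_Z$ norm at most $CK^{3/4}\gamma^2$. Moreover $\|(\mathcal B_\eta-\mathcal B_0)(u,u)\|_Y\le CK^3|\gamma|^3\le C\gamma^2$. Since $\varepsilon|\gamma|\le M$,
$$\|\mathcal C_R(U)\|_{L^2_Z}\le CK^{3/4}|\gamma| .\tag{9.4}$$

*Step 3: low frequencies.* The pair $(u,p)$ solves (3.2) with $\zeta=b=0$ and
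$$f=-\tau\mathcal C_R+f_1,\qquad g=(\Delta_S+2)\eta\,\omega+g_1 .$$
Here $f_1$ is supported in $B_2$, and $\|f_1\|_2+|g_1|_0\le C(|\gamma|+K^2\gamma^2)\le C|\gamma|$.

Since $\int_S\eta=0$, there is a solenoidal field supported in $B_2$, equal to $\eta\omega$ on $S$, with $H^1$ norm at most $C|\eta|_{1/2}$. Testing with it gives $|\eta|_1\le CK^{3/4}|\gamma|$.

Let $\mathbf 1_<$ be the Fourier cut-off to $|\xi|\le1$. In (3.4), the distribution $\ell'+\tau\mathcal C_R$ is supported in $\overline B_2$, and its Fourier transform is at most $CK^{3/4}|\gamma|$ on $|\xi|\le1$. Together with Step 1, this gives
$$\|\mathbf 1_<\mathbb P(\tau\mathcal C_R)\|_{\dot H^{-1}}\le CK^{3/4}|\gamma| .$$
The field $\mathbf 1_<(I-\mathbb P)(\tau\mathcal C_R)$ is the gradient of a smooth function, which we absorb into the pressure. By (9.4), the rest of $\tau\mathcal C_R$ has norm at most $CK^{3/4}|\gamma|$ in $Y$.

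Now (9.1) and (5.2) yield
$$\|u\|_X+|\eta|_{7/2}\le CK^{3/4}|\gamma| .$$
Fix $K$ so large that $CK^{3/4}<K$, and put $\gamma_0=K^{-3}$. Then no solution lies on the boundary of (9.2).

### Removing the truncation

For each $R$ we now have a solution with $\tau=1$, bounded by $C|\gamma|$ in $(X\cap\dot H^1)\times H^{7/2}_*$. The equations bound $\nabla p$ in $L^2$ and $[p]$ in $H^{3/2}(S)$.

Let $R\to\infty$ along a weakly convergent subsequence. The equations are linear in the highest derivatives, and all lower derivatives converge strongly on compact sets. So the limit is a steady solution of (2.3) with the stated bounds.

By (9.3) and lower semicontinuity,
$$2\int\mu|Dv|^2\le-\frac{4\pi}{3}\gamma a_3 .$$
If $v$ vanished, then $\kappa+\gamma y_3$ would be constant on $\Gamma$. Integrating against $n_3$ would then give $\gamma=0$. Hence $v\ne0$ and $\gamma a_3<0$. ∎
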